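\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Dp}{D_{16}^+}

\theoremstyle{plain}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{Theorem}{Theorem}
\newtheorem*{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}

\title{Stable Schottky Forms in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
The difference of the theta series of the two even unimodular lattices of rank $16$, divided by its content, is shown to vanish on the Jacobians of all curves of all genera in characteristic $31$, and in no other characteristic. Thus a conjecture of Belavin, Knizhnik, Morozov, D'Hoker and Phong, which is false over the complex numbers, holds in exactly one characteristic. In particular, stable Schottky forms exist in positive characteristic. We construct such forms also in characteristics $3$, $5$ and $7$. The proofs combine the Schottky--Jung relations with the counting of orbits of automorphisms of prime order.
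\end{abstract}

\section{Statement of Results}

Let $F_g$ be the difference of the theta series of degree $g$ of the lattices $E_8\oplus E_8$ and $\Dp$. It is zero for $g\le3$ \cite{Kn}, and $F_4$ is a multiple of Schottky's equation for the Jacobians of genus $4$ \cite{Ig}. Belavin, Knizhnik and Morozov, and later D'Hoker and Phong, conjectured that $F_g$ vanishes on the Jacobian locus for every $g$ (see \cite[\S1]{GSM} for the history). It does vanish on hyperelliptic Jacobians \cite{Po}, but Grushevsky and Salvati Manni \cite{GSM} disproved the conjecture for $g\ge5$. Codogni and Shepherd-Barron \cite{CS} then showed that there are no \emph{stable Schottky forms} at all: no nonzero linear combination of theta series of even unimodular lattices of a given rank vanishes on the Jacobians of every genus. For the relation to vertex algebras see \cite{GV,CC}.

These are results about complex curves. Theta series have integral coefficients, so both questions can be asked in any characteristic, and to our knowledge neither has been answered in any positive characteristic. We settle the first one completely. It turns out that the answer to both can be the opposite of the complex one.

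\begin{MainTheorem}
The modular form
\[
J_g=\frac{F_g}{2^{14}\cdot3^2\cdot5\cdot7}
\]
has integral Fourier coefficients, and for $g\ge4$ one of them equals $1$. Let $g\ge5$ and let $p$ be a prime. Then $J_g$ vanishes at the Jacobians of all curves of genus $g$ in characteristic $p$ if and only if $p=31$.
\end{MainTheorem}

Let us explain the terms. Lattices are positive definite, roots are vectors with $x\cdot x=2$, and curves are smooth, projective and of genus at least $2$. Modular forms are Siegel modular forms for $\Sp(2g,\Z)$. We write them as $f=\sum_Tc(T)q^T$ with $q^T=\exp(\pi i\operatorname{tr}T\tau)$, and call $f$ \emph{integral} if all $c(T)$ are integers. The theta series of degree $g$ of a lattice $L$ is
\[
\theta_L=\sum_{x_1,\dots,x_g\in L}q^{(x_i\cdot x_j)} .
\]
Congruences between such series are meant coefficientwise.

By the $q$-expansion principle \cite[Ch.~V]{FC} an integral form of weight $k$ is a section of the $k$-th power of the Hodge line bundle $\lambda$ on the moduli stack of principally polarized abelian varieties over $\Z$. It therefore has a value $f(A)\in\lambda(A)^k$ at such a variety $A$ over any field. It vanishes at all $A$ in characteristic $p$ only if $f\equiv0\bmod p$. Thus $J_g=0$, for $g\ge4$, is a nontrivial equation in every characteristic.

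A \emph{stable form} is a sequence of modular forms $f_g$ of degree $g=1,2,\dots$ and of the same weight, each of which is the image of the next under Siegel's $\Phi$-operator. By a \emph{stable Schottky form in characteristic $p$} we mean an integral stable form which is not divisible by $p$, but which vanishes at the Jacobians of all curves of all genera in characteristic $p$. The sequence $(J_g)$ is such a form for $p=31$. This is not the only prime for which they occur.

\begin{Theorem}\label{thm-small}
Stable Schottky forms exist in each of the characteristics $3$, $5$, $7$ and $31$.
\end{Theorem}

The normalization of $J_g$ can be read off from one coefficient. Let us count the ways of choosing a root together with an ordered triple of mutually orthogonal roots having product $-1$ with it. In $E_8\oplus E_8$ there are $480\cdot56\cdot27\cdot10$ choices, and in $\Dp$ there are $480\cdot6\cdot(2\cdot14\cdot26)$. Hence the coefficient of $F_4$ at any Gram matrix of the root lattice $D_4$ is
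\begin{equation}\label{eq-D4}
7257600-2096640=2^{14}\cdot3^2\cdot5\cdot7 .
\end{equation}

One consequence of the main theorem is that the ideal of modular forms vanishing on the Jacobian locus does not commute with reduction.

\begin{Corollary}
For $g>16$ the equation $J_g=0$ for Jacobians in characteristic $31$ is not the reduction of an equation of weight $8$ for complex Jacobians.
\end{Corollary}

\begin{proof}
For $g>16$ every form of weight $8$ is a linear combination of $\theta_{E_8}^2$ and $\theta_{\Dp}$ \cite{Fr}. If it vanishes on the complex Jacobians then its constant term is zero, as one sees by degenerating to a rational curve with $g$ nodes. It is then a multiple of $F_g$, and hence zero by \cite{GSM}.
\end{proof}

The number $31$ enters the proof in two independent ways. In the proof of vanishing it is the order $2^5-1$ of an element of $\GL(5,\F_2)$. In the proof of the converse it is $h+1$, where $h=30$ is the Coxeter number of $E_8$ and of $D_{16}$. We do not know whether there are stable Schottky forms in characteristics other than those of Theorem~\ref{thm-small}. The pairs of Niemeier lattices with Coxeter numbers $10$, $12$ and $18$ suggest $11$, $13$ and $19$ as candidates.

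\section{Proof of the Main Theorem}\label{sec-main}

We shall write $\theta_{E_8}^2$, on the Jacobian locus, as a sum of square roots of products of $32$ theta constants. An automorphism of order $31$ permutes the terms, and the fixed terms add up to a multiple of $\theta_{\Dp}$.

The ingredients have the following origins. The square roots were studied by Salvati Manni \cite{SM}. An identity closely related to Theorem~\ref{thm-roots}(ii) below, extending identities of Igusa \cite{Ig}, is proved in \cite{GSM}, where arithmetic questions are not considered. In conformal field theory it corresponds to the twisted construction of \cite{DGM}. Counting orbits is the standard way to obtain congruences between theta series; see \cite[Theorems~1 and~2]{Sk}, where it is applied to lattice vectors and to a sum over a finite module without nonzero fixed points.

For $m=(m',m'')\in\Z^g\times\Z^g$ put
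\[
\theta[m](\tau)=\sum_{n\in\Z^g+m'/2}\exp\pi i\,(n^t\tau n+n\cdot m'') .
\]
This is zero if $m$ is odd, i.e.\ if $m'\cdot m''$ is odd. One has
\begin{gather}
\theta[m+2k]=(-1)^{m'\cdot k''}\theta[m],\label{eq-shift}\\
\theta_{E_8}=2^{-g}\sum_{m\bmod2}\theta[m]^8,\qquad
\theta_{\Dp}=2^{-g}\sum_{m\bmod2}\theta[m]^{16}.\label{eq-power}
\end{gather}

It is convenient to have a notation free of coordinates. For a complex principally polarized abelian variety $A$ let $S(A)$ be the set of quadratic forms on $H_1(A,\F_2)$ whose polar form is the symplectic pairing. It is an affine space under $V(A)=H^1(A,\F_2)$. A symplectic basis $\mathbf a_i,\mathbf b_i$ of $H_1(A,\Z)$ yields a period matrix $\tau$ and the generator $(2\pi i)^gdz_1\wedge\dots\wedge dz_g$ of $\lambda(A)$. It also identifies $S(A)$ and $V(A)$ with $\F_2^{2g}$: the coordinates $m'$ and $m''$ are the values at the $\mathbf a_i$ and at the $\mathbf b_i$. The transformation law of the theta constants says that $\theta[\delta]^8$ is a well-defined element of $\lambda(A)^4$ for every $\delta\in S(A)$. If $A$ is the Jacobian of a curve $C$ we write $S(C)$, $\lambda(C)$, $f(C)$, and so on.

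\begin{Lemma}\label{lem-cube}
The product
\[
R(m_0,\dots,m_4)=\prod_{x\in\{0,1\}^4}\theta[m_0+x_1m_1+\dots+x_4m_4]
\]
defines, for every affine map $\psi:\F_2^4\to S(A)$, an element $R_A(\psi)$ of $\lambda(A)^8$ which is independent of all choices. One has $R_A(\psi\circ h)=R_A(\psi)$ for $h\in\GL(4,\F_2)$, and
\[
\sum_\psi R_A(\psi)=2^{5g}\,\theta_{\Dp}(A).
\]
\end{Lemma}

\begin{proof}
Write $m(x)=m_0+\sum x_im_i$. The sum of $m'(x)$ over a face of the cube of dimension at least $2$ is even. By \eqref{eq-shift}, adding a fixed even vector to the characteristics on such a face does not change the product. Hence $R$ depends only on the $m_i$ modulo $2$. For the same reason it does not change if $m_1$ is replaced by $m_1+m_2$, since this permutes the characteristics except that $2m_2$ is added to those on one face of dimension $2$. As $R$ is symmetric in $m_1,\dots,m_4$, it is invariant under $\GL(4,\F_2)$.

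For the independence of the basis we use generators of $\Sp(2g,\Z)$. If $U$ is a symmetric integral matrix with diagonal $U_0$, then
\begin{align*}
\theta[m',m''](\tau+U)&=e^{-\pi i(m'^tUm'+2U_0\cdot m')/4}\,\theta[m',m''+Um'+U_0](\tau),\\
\theta[m',m''](-\tau^{-1})&=e^{\pi i\,m'\cdot m''/2}\det(\tau/i)^{1/2}\,\theta[m'',-m'](\tau).
\end{align*}
In both cases the root of unity belonging to $m(x)$ is $e^{\pi iQ(x)/4}$, where $Q(x)=c_0+\sum c_ix_i+2\sum_{i<j}c_{ij}x_ix_j$ with integers $c_0,c_i,c_{ij}$. The sum of $Q$ over the cube is divisible by $8$. Thus $R$ transforms with weight $8$ and without a multiplier.

For the last formula index the coordinates of $\R^{16}$ by $x\in\{0,1\}^4$. For $a\in\{0,1\}^5$ define $\hat a\in\Z^{16}$ by $\hat a(x)=a_0+\sum a_ix_i$. Then $\hat a\cdot\hat b\equiv0\bmod4$ and $\hat a\cdot\hat a\equiv0\bmod8$. Let $K$ consist of the vectors of $\Z^{16}$ which have even product with all $\hat b$. It has index $32$, and so $L=\bigcup_a(K+\hat a/2)$ is an even unimodular lattice.

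The vectors $u_y(x)=\frac14(-1)^{x\cdot y}$, for $y\in\{0,1\}^4$, are orthonormal. Each of $2u_0$ and $u_0-u_y$ ($y\neq0$) is half the characteristic function of $\F_2^4$ or of an affine hyperplane. It therefore has integral product with $K$ and with all $\hat a/2$, and lies in $L$. Hence $L$ contains $D_{16}$, and $L\cong\Dp$.

Now let $m_0,\dots,m_4$ run through $\{0,1\}^{2g}$. Let $a_j\in\{0,1\}^5$ collect the $j$-th entries of the $m_i'$, and $b_j$ those of the $m_i''$. Multiplying out gives
\[
R(m_0,\dots,m_4)=\sum_{v_j\in\Z^{16}+\hat a_j/2}q^{(v_i\cdot v_j)}\exp\Big(\pi i\sum_jv_j\cdot\hat b_j\Big).
\]
Since $\hat a_j\cdot\hat b_j/2$ is even, summation over $b_j$ gives the factor $2^5$ if $v_j\in K+\hat a_j/2$, and $0$ otherwise. The total sum is thus $2^{5g}\theta_L$.
\end{proof}

We next recall the Schottky--Jung relations \cite{FR}; see also \cite{Mu2}. Let $C$ be a complex curve and $0\ne\eta\in V(C)$. Let $P$ be the Prym variety of the double cover defined by $\eta$. The space $H_1(P,\F_2)$ is canonically the quotient of $\ker\eta$ by its radical: if $\iota$ is the covering involution, the class of $x-\iota x$ corresponds to the image of $x$ in $C$. Choose canonical cycles on $C$ for which $\eta$ has the coordinates $\eta_0=(0,e_g)$, with $e_g$ the last unit vector. The radical is then spanned by $\mathbf a_g$, and the cycles $\mathbf a_i,\mathbf b_i$ with $i<g$ give a symplectic basis for $P$, with period matrix $\rho$, say. The relations state that there is a number $\mu\ne0$ such that, for all $m\in\Z^{2g}$,
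\begin{equation}\label{eq-SJ}
\theta[m](\tau)\,\theta[m+\eta_0](\tau)=
\begin{cases}
\mu\,\theta[\overline m](\rho)^2&\text{if $m'_g$ is even},\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Here $\overline m$ is obtained by omitting $m'_g$ and $m''_g$. (In the second case one of the two characteristics is odd.)

Let $S_\eta\subset S(C)$ be the set of forms which vanish on the radical. Every $\delta\in S_\eta$ induces a form $\overline\delta\in S(P)$. The map $\delta\mapsto\overline\delta$ is affine and two-to-one, and in coordinates it is $m\mapsto\overline m$. Multiplication by $\mu^8$ defines a linear map $\kappa_\eta:\lambda(P)^8\to\lambda(C)^8$ with
\begin{equation}\label{eq-kappa}
\kappa_\eta\big(\theta[\overline\delta]^{16}\big)=\theta[\delta]^8\,\theta[\delta+\eta]^8\qquad(\delta\in S_\eta).
\end{equation}
The theta constants of $P$ are not all zero. Hence \eqref{eq-kappa} shows that $\kappa_\eta$ does not depend on the choice of cycles and varies holomorphically in families.

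Write an affine map $\varphi:\F_2^5\to S(C)$ as $\varphi(x,x_5)=\psi(x)+x_5\eta$ with $x\in\F_2^4$, and define an element of $\lambda(C)^8$ by
\[
\Pi(\varphi)=
\begin{cases}
R_C(\psi)&\text{if }\eta=0,\\
\kappa_\eta\big(R_P(\overline\psi)\big)&\text{if $\eta\ne0$ and $\psi$ has values in $S_\eta$},\\
0&\text{otherwise.}
\end{cases}
\]
This definition singles out the fifth coordinate. The point of the next theorem is that the result is nevertheless symmetric.

\begin{Theorem}\label{thm-roots}
For every complex curve $C$ of genus $g$ the following holds.
\begin{enumerate}
\item[(i)] $\Pi(\varphi)^{16}=\prod_{x\in\F_2^5}\theta[\varphi(x)]^8$. If $\varphi$ is constant with value $\delta$, then $\Pi(\varphi)=\theta[\delta]^{16}$.
\item[(ii)] $\sum_\varphi\Pi(\varphi)=2^{6g}\,\theta_{E_8}(C)^2$.
\item[(iii)] $\Pi(\varphi\circ\sigma)=\Pi(\varphi)$ for every $\sigma\in\GL(5,\F_2)$ of odd order.
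\end{enumerate}
\end{Theorem}

\begin{proof}
Part (i) follows from the definition and \eqref{eq-SJ}.

For (ii) fix $\eta\ne0$. Every affine map $\F_2^4\to S(P)$ has $2^5$ affine lifts to $S_\eta$. By Lemma~\ref{lem-cube}, \eqref{eq-power}, \eqref{eq-SJ} and \eqref{eq-kappa}, the sum of $\Pi(\varphi)$ over all $\psi$ is
\[
2^{5g}\kappa_\eta\big(\theta_{\Dp}(P)\big)
=2^{4g+1}\sum_{\overline\delta\in S(P)}\kappa_\eta\big(\theta[\overline\delta]^{16}\big)
=2^{4g}\sum_{\delta\in S(C)}\theta[\delta]^8\,\theta[\delta+\eta]^8 .
\]
By Lemma~\ref{lem-cube} the last expression is also the value of the sum for $\eta=0$. Summing over $\eta$ gives $2^{4g}\big(\sum_\delta\theta[\delta]^8\big)^2$, which is (ii).

For (iii) we may assume that all values of $\varphi$ are even, since otherwise both sides vanish by (i). In particular $\psi$ has values in $S_\eta$ if $\eta\neq0$.

Suppose first that $\varphi$ is not injective. Then there are affine maps $\psi':\F_2^4\to S(C)$ with the same image as $\varphi$ and with $\psi'(0)=\varphi(0)$. They form one orbit under $\GL(4,\F_2)$. Since $\varphi\circ\sigma$ leads to the same maps $\psi'$, it suffices to show $\Pi(\varphi)=R_C(\psi')$. This is clear for $\eta=0$. Otherwise take coordinates with $\eta=\eta_0$, and let $\psi$ be given by $m_0,\dots,m_4$. We may compose $\psi$ with an element of $\GL(4,\F_2)$, and we may add $\eta_0$ to any of $m_1,\dots,m_4$, without changing $\Pi(\varphi)$, $\varphi(0)$ or the image of $\varphi$. The vectors $m_1,\dots,m_4$ are linearly dependent in $\F_2^{2g}/\langle\eta_0\rangle$, so we can achieve $m_4=0$. Then, by \eqref{eq-SJ},
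\[
\Pi(\varphi)=\prod_{x\in\{0,1\}^3}\mu\,\theta\big[\,\overline{m(x)}\,\big](\rho)^2=R(m_0,m_1,m_2,m_3,\eta_0)(\tau),
\]
as required.

Now let $\varphi$ be injective. We let $C$ vary in Teichm\"uller space, which is connected and over which $S(C)$ is constant. By (i) the holomorphic sections $\Pi(\varphi\circ\sigma)$ and $\Pi(\varphi)$ have the same $16$th power. Hence $\Pi(\varphi\circ\sigma)=\varepsilon\,\Pi(\varphi)$ with a constant $\varepsilon$ satisfying $\varepsilon^{16}=1$.

Identify $V(C)$ with $H_1(C,\F_2)$ by the symplectic pairing. If $\delta$ is even, then $\delta+v$ is even if and only if $\delta(v)=0$. An injective $\varphi$ with even values thus amounts to an even form $\delta$ and an ordered basis of a five-dimensional subspace on which $\delta$ vanishes. By Witt's theorem $\Sp(2g,\F_2)$, and hence the mapping class group, is transitive on these data. The definition of $\Pi$ does not involve the marking, and mapping classes commute with $\varphi\mapsto\varphi\circ\sigma$. Therefore the same $\varepsilon$ serves for all injective $\varphi$ with even values. If $r$ is the order of $\sigma$, it follows that $\Pi(\varphi)=\varepsilon^r\Pi(\varphi)$. As $r$ is odd, either $\varepsilon=1$ or $\Pi(\varphi)$ is identically zero. In both cases (iii) holds.
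\end{proof}

For the converse part of the main theorem we use Schottky uniformization. Let $a_1,b_1,\dots,a_g,b_g$ be distinct complex numbers, let $y_1,\dots,y_g$ be small and nonzero, and let $\Gamma$ be generated by the M\"obius transformations $\gamma_i$ with
\[
\frac{\gamma_iz-a_i}{\gamma_iz-b_i}=y_i\,\frac{z-a_i}{z-b_i}.
\]
Write $[a,b;c,d]=\frac{(a-c)(b-d)}{(a-d)(b-c)}$. The curve uniformized by $\Gamma$ has normalized differentials $w_i(z)\,dz$ and periods $q_{ij}=\exp(2\pi i\tau_{ij})$ given by
\begin{equation}\label{eq-periods}
\begin{split}
w_i(z)&=\sum_{\gamma\in\Gamma/\langle\gamma_i\rangle}\Big(\frac1{z-\gamma a_i}-\frac1{z-\gamma b_i}\Big),\\
q_{ij}&=\prod_{\gamma\in\langle\gamma_i\rangle\backslash\Gamma/\langle\gamma_j\rangle}[a_i,b_i;\gamma a_j,\gamma b_j],
\end{split}
\end{equation}
where for $i=j$ the factor for $\gamma=1$ is to be replaced by $y_i$.

Let $B_g$ be the ring generated over $\Z$ by indeterminates $a_i,b_i$ and the inverses of their differences. We need the following results of Ichikawa \cite{Ic}, which rest on \cite{MD}. The $q_{ij}$ expand into elements of $B_g[[y_1,\dots,y_g]]$. The constant term of $q_{ii}/y_i$ is $1$, and that of $q_{ij}$ for $i\ne j$ is $r_{ij}=[a_i,b_i;a_j,b_j]$. Substituting them into the Fourier expansion of a form $f$ gives a power series $\widehat f$ in the $y_i$. If $f$ is integral and vanishes at all Jacobians in characteristic $p$, then $\widehat f\equiv0\bmod p$.

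The first term of $F_5$ at the boundary of the moduli space of curves was studied in \cite{GSM,CS}. We need its exact value.

\begin{Theorem}\label{thm-boundary}
Write $J_4=\sum_Tc(T)q^T$. The coefficient of $y_1y_2y_3y_4y_5$ in $\widehat J_5$ is
\[
31\,(a_5-b_5)^2\sum_{i,j=1}^4Q^0_{ij}
\Big(\frac1{a_5-a_i}-\frac1{a_5-b_i}\Big)\Big(\frac1{b_5-a_j}-\frac1{b_5-b_j}\Big).
\]
Here $Q^0_{ij}=\sum_Tc(T)\,T_{ij}\prod_{k<l}r_{kl}^{T_{kl}}$, the sum being over the positive definite integral $T$ of size $4$ whose diagonal entries all equal $2$.
\end{Theorem}

\begin{proof}
Put $a=a_5$, $b=b_5$, $y=y_5$. Let $\tau$, $q_{ij}$, $w_i$ refer to the curve of genus $4$ uniformized by $\gamma_1,\dots,\gamma_4$, and let $E$ be its prime form in the coordinate $z$. For $i,j\le4$ the periods of the curve of genus $5$ are
\begin{gather*}
q^*_{ij}=q_{ij}\Big(1+y(a-b)^2\big(w_i(a)w_j(b)+w_j(a)w_i(b)\big)+O(y^2)\Big),\\
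q^*_{i5}=e^{Z_i}+O(y),\qquad q^*_{55}=y\,\frac{(a-b)^2}{E(a,b)^2}+O(y^2),
\end{gather*}
where $Z_i=\int_b^aw_i\,dz$. These are the usual degeneration formulas (cf.~\cite{Ya}), and they follow from \eqref{eq-periods}. For the first one, only the words which contain $\gamma_5^{\pm1}$ exactly once contribute to the linear term. One has
\[
[s,t;\gamma_5s',\gamma_5t']=1+y(a-b)^2\Big(\frac1{a-s}-\frac1{a-t}\Big)\Big(\frac1{b-s'}-\frac1{b-t'}\Big)+O(y^2),
\]
and likewise for $\gamma_5^{-1}$ with $a$ and $b$ interchanged. For the last one use the product formula $(a-b)^2/E(a,b)^2=\prod_{\gamma\neq1}[a,b;\gamma a,\gamma b]$.

Up to $O(y^2)$ the value of $J_5$ is the sum of two terms, the value of $J_4$ at $(q^*_{ij})_{i,j\le4}$ and $q^*_{55}\,u(Z)$. Here $u$ is the first Fourier--Jacobi coefficient of $J_5$ at $\tau$. Put
\[
Q_{ij}=\sum_Tc(T)\,T_{ij}\,q^T,\qquad M=(a-b)^2\sum_{i,j=1}^4Q_{ij}\,w_i(a)w_j(b).
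\]
Since $J_4(\tau)=0$, the first term is $yM+O(y^2)$.

The function $u(z)$ is the difference, for $L=E_8\oplus E_8$ and $L=\Dp$, of the series
\[
\sum_{\alpha\text{ root of }L}\ \sum_{x_1,\dots,x_4\in L}q^{(x_i\cdot x_j)}\exp\Big(\sum_iz_i\,\alpha\cdot x_i\Big),
\]
divided by the number \eqref{eq-D4}. The substitutions $x_i\mapsto x_i+n_i\alpha$ show that it is a theta function of second order. Both lattices have $480$ roots, and in both $\sum_\alpha(\alpha\cdot x)(\alpha\cdot x')=60\,x\cdot x'$. Hence
\[
u(0)=480\,J_4(\tau)=0,\qquad\partial_i\partial_ju(0)=60\,Q_{ij}.
\]
Every theta function $u$ of second order satisfies
\[
\frac{u(Z)}{E(a,b)^2}=u(0)\,\Omega(a,b)+\frac12\sum_{i,j}\partial_i\partial_ju(0)\,w_i(a)w_j(b),
\]
where $\Omega$ is the normalized bidifferential of the second kind. Indeed, for $u(z)=\vartheta(z+e)\vartheta(z-e)$, with Riemann's theta function $\vartheta$, this is \cite[Corollary~2.12]{Fay}, and these products span the space of all $u$. Thus the second term is $30\,yM+O(y^2)$, and the coefficient of $y$ in $\widehat J_5$ is $31M$.

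Finally, $J_3=0$, so $c(T)\neq0$ only for positive definite $T$. The series $Q_{ij}$ is therefore divisible by $y_1y_2y_3y_4$, and the quotient has constant term $Q^0_{ij}$. The theorem follows.
\end{proof}

The integrality of $J_g$ is a statement about lattices alone. It is proved in the Appendix.

\begin{Theorem}\label{thm-content}
In every degree $\theta_{E_8}^2\equiv\theta_{\Dp}\bmod2^{14}\cdot3^2\cdot5\cdot7$.
\end{Theorem}

It remains to explain the passage to characteristic $p$. Fix an isomorphism of fields $\C\cong\C_p$, and let $|\cdot|$ be the resulting $p$-adic absolute value on $\C$. If the principally polarized abelian variety $A$ has good reduction, its integral model defines a norm $\|\cdot\|$ on each line $\lambda(A)^k$. For an integral form $f$ we have $\|f(A)\|\le1$, with strict inequality exactly when $f$ vanishes at the reduction of $A$. Every curve over $\overline\F_p$ lifts to the Witt vectors, and such curves are dense in the moduli space in characteristic $p$. So $f$ vanishes at all Jacobians in characteristic $p$ as soon as $\|f(C)\|<1$ for all these lifts $C$.

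\begin{Lemma}\label{lem-norm}
Let $h_1,\dots,h_r$ be holomorphic functions on the Siegel upper half space, given by Fourier series with integral coefficients and semidefinite exponents. Suppose that they are permuted by $\Sp(2g,\Z)$ acting with weight $k$. Then $\|h_i(A)\|\le1$ whenever $A$ has good reduction. In particular $\|\theta[\delta]^8\|\le1$ for all $\delta\in S(A)$.
\end{Lemma}

\begin{proof}
The coefficients of $\prod_i(X-h_i)$ are integral modular forms. The $h_i(A)$ are thus the roots of a monic polynomial with coefficients of norm at most~$1$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The first assertion follows from Theorem~\ref{thm-content} and \eqref{eq-D4}.

Let $p=31$, and let $C$ be a curve of any genus $g\geq2$ with good reduction. Identify $\F_2^5$ with $\F_{32}$, and let $\sigma$ be multiplication by a generator of $\F_{32}^*$. It has order $31$. Since $\sigma-1$ is invertible, $\varphi\circ\sigma=\varphi$ holds only for constant $\varphi$. Theorem~\ref{thm-roots} and \eqref{eq-power} give
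\[
2^{6g}\,\theta_{E_8}(C)^2=2^g\,\theta_{\Dp}(C)+31\sum_\varphi\Pi(\varphi),
\]
where $\varphi$ runs through one map from each orbit of length $31$. By Theorem~\ref{thm-roots}(i) and Lemma~\ref{lem-norm} we have $\|\Pi(\varphi)\|\le1$. As $2^5\equiv1\bmod31$, we obtain $\|J_g(C)\|=\|F_g(C)\|<1$. So $J_g$ vanishes at all Jacobians in characteristic $31$, for every $g$.

Now let $p\ne31$ and $g\geq5$. Setting $y_6=\dots=y_g=0$ in $\widehat J_g$ gives $\widehat J_5$. It therefore suffices to show that the coefficient in Theorem~\ref{thm-boundary} is nonzero modulo $p$. Its iterated residue at $a_5=a_1$ and $b_5=a_4$ is $31(a_1-a_4)^2Q^0_{14}$. We evaluate $Q^0_{14}$ at the following point over $\F_p((s))$:
\begin{align*}
(a_1,a_2,a_3,a_4)&=(0,\ s^2,\ s,\ s+s^2),\\
(b_1,b_2,b_3,b_4)&=(1,\ 1+s,\ 1+s^2,\ 1+s+s^2).
\end{align*}
Here $r_{12},r_{13},r_{24},r_{34}$ have order $3$ in $s$, and $r_{14},r_{23}$ have order $2$. So $\prod r_{kl}^{T_{kl}}$ has order
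\[
(T_{12}+T_{13}+T_{24}+T_{34})+2\sum_{k<l}T_{kl}.
\]
Let $T$ be the Gram matrix of linearly independent roots $x_1,\dots,x_4$. Then $|T_{kl}|\le1$ for $k\neq l$, and $8+2\sum_{k<l}T_{kl}\ge2$ because $\sum x_k\ne0$. The order is thus at least $-10$. Equality holds if and only if $T_{12}=T_{13}=T_{24}=T_{34}=-1$ and $T_{14}+T_{23}=1$. Exactly one such $T$ has $T_{14}\ne0$, namely the one with $T_{14}=1$, $T_{23}=0$. For it, $x_2$, $x_3$ and $x_4-x_1$ are orthogonal roots having product $-1$ with $x_1$. It is therefore a Gram matrix of $D_4$, and $c(T)=1$ by \eqref{eq-D4}. Hence $Q^0_{14}$ has order exactly $-10$, and is not zero modulo $p$.
\end{proof}

\section{Proof of Theorem~\ref{thm-small}}

For $p=3,5,7$ we start from a congruence which holds for all abelian varieties and apply it to Prym varieties. This is the classical method of Schottky and Jung, with a congruence in the place of an identity.

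Call an even unimodular lattice $L$ \emph{framed} if its rank $n$ is divisible by $16$ and if $n$ mutually orthogonal roots $\alpha_1,\dots,\alpha_n$ have been chosen. Then $L$ consists of the vectors $\frac12\sum t_k\alpha_k$ with $t$ modulo $2$ in a doubly even self-dual binary code. The vector $v=\frac12\sum\alpha_k$ lies in $L$ but not in $2L$, and $v\cdot v\equiv0\bmod8$. For $m\in\{0,1\}^{2g}$ put
\[
\theta_L[m]=\sum_{x_j\in L+m'_jv/2}(-1)^{\sum_jm''_j\,x_j\cdot v}\,q^{(x_i\cdot x_j)} .
\]
These series have integral coefficients and are multiplicative for direct sums. Because $v\cdot v\equiv0\bmod8$, the substitution $\tau\mapsto\tau+U$ replaces $m''$ by $m''+Um'$ modulo $2$, and by Poisson summation $\tau\mapsto-\tau^{-1}$ acts, with weight $n/2$, by interchanging $m'$ and $m''$. They therefore define elements $\theta_L[\eta](A)$ of $\lambda(A)^{n/2}$ for $\eta\in V(A)$, and Lemma~\ref{lem-norm} applies to them. Moreover
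\begin{equation}\label{eq-neighbor}
2^{-g}\sum_m\theta_L[m]=\theta_{\widetilde L},\qquad
\widetilde L=\{x\in L+\Z\tfrac v2:\ x\cdot v\text{ even}\},
\end{equation}
and the neighbor $\widetilde L$ of $L$ is again even and unimodular.

\begin{Lemma}\label{lem-prym}
Let $C$ be a complex curve, $0\neq\eta\in V(C)$, and let $P$ be the Prym variety. For every framed lattice $L$ of rank $n$,
\[
\theta_L[\eta](C)=\kappa_\eta^{\otimes n/16}\big(\theta_L(P)\big).
\]
If $p$ is odd and $C$ has good reduction, then so has $P$, and $\|\kappa_\eta\|\le1$.
\end{Lemma}

\begin{proof}
Take coordinates as in \eqref{eq-SJ}. A $g$-tuple of codewords has $n$ columns $c_1,\dots,c_n\in\F_2^g$. Summing over all such tuples, we have
\begin{equation}\label{eq-code}
\theta_L(\tau)=\sum\prod_{k=1}^n\theta[c_k,0](2\tau),\qquad
\theta_L[\eta_0](\tau)=\sum\prod_{k=1}^n\theta[c_k,e_g](2\tau).
\end{equation}
The factor $\theta[c,e_g]$ vanishes if the last entry of $c$ is $1$. So the second sum runs in effect over $(g-1)$-tuples of codewords. For any $e\in\Z^g$ the addition formula reads
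\[
\theta[m',m''](\tau)\,\theta[m',m''+e](\tau)=\sum_{c\in\F_2^g}(-1)^{c\cdot m''}\theta[c,e](2\tau)\,\theta[c+m',e](2\tau).
\]
Insert it into both sides of \eqref{eq-SJ} and apply Fourier inversion in $\overline m''$. This gives, for all $c,c'\in\F_2^{g-1}$,
\[
\theta[(c,0),e_g](2\tau)\,\theta[(c',0),e_g](2\tau)=\mu\,\theta[c,0](2\rho)\,\theta[c',0](2\rho).
\]
Hence $\theta_L[\eta_0](\tau)=\mu^{n/2}\theta_L(\rho)$.

For odd $p$ the \'etale double cover of $C$ has good reduction, and hence so has $P$. By \cite{MB} one has $\|\theta[\overline\delta]^8\|<1$ exactly when the corresponding symmetric theta divisor of the reduction of $P$ contains the origin. In odd characteristic this cannot happen for all $\overline\delta$, because the pullbacks of these divisors under multiplication by $2$ span the linear system $|4\Theta|$ \cite{Mu1}, which has no base points. So $\|\theta[\overline\delta]^{16}\|=1$ for some $\overline\delta$. Now $\|\kappa_\eta\|\le1$ follows from \eqref{eq-kappa} and Lemma~\ref{lem-norm}.
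\end{proof}

We call a vector $x$ of a framed lattice even or odd according to the parity of $x\cdot v$.

\begin{Lemma}\label{lem-criterion}
Let $d$ be a power of an odd prime $p$. Let $X$ and $Y$ be framed lattices of the same rank with $\theta_X\equiv\theta_Y\bmod d$ in every degree. Suppose that the numbers of tuples of vectors in $X$ and in $Y$ with some prescribed Gram matrix and some prescribed parities are incongruent modulo $d$. Then there is a stable Schottky form in characteristic $p$.
\end{Lemma}

\begin{proof}
Let $K=\Dp$, framed by the roots $e_{2i-1}\pm e_{2i}$. It has $224$ even and $256$ odd roots. Put $G[m]=\theta_X[m]-\theta_Y[m]$ and
\[
H_j=2^{-g}\sum_mG[m]\,\theta_K[m]^j\qquad(j\ge0).
\]
By \eqref{eq-neighbor}, $H_j$ is the difference of the theta series of the neighbors of $X\oplus K^j$ and $Y\oplus K^j$. It is thus an integral stable form. Let $C$ have good reduction. Since $(\theta_X-\theta_Y)/d$ is integral in degrees $g$ and $g-1$, Lemma~\ref{lem-prym} gives $\|G[\eta](C)\|\le|d|$ for all $\eta$. By Lemma~\ref{lem-norm} we obtain $\|H_j(C)\|\le|d|$.

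It suffices to find a $j$ such that $H_j$ is not divisible by $d$. For then the quotient of $H_j$ by the highest power of $p$ which divides it in all degrees is a stable Schottky form.

By hypothesis and Fourier inversion there are a degree $g$ and an $m_0=(0,m_0'')$ with $G[m_0]\not\equiv0\bmod d$. For $m\ne m_0$ we have $\theta_K[m]\not\equiv\theta_K[m_0]\bmod p$. Indeed, if $m'\ne0$ the constant terms are $0$ and $1$. If $m'=0$ and $m''$ differs from $m_0''$ in the $i$-th entry, the coefficients at $T=2e_ie_i^t$ are $480$ and $-32$ in some order. Expanding the polynomial $\prod_{m\ne m_0}(t-\theta_K[m])$ in powers of $t$ shows that
\[
G[m_0]\prod_{m\ne m_0}\big(\theta_K[m_0]-\theta_K[m]\big)
\]
is a linear combination of the $H_j$ whose coefficients are Fourier series over $\Z$. Fourier series over $\F_p$ with semidefinite exponents of bounded denominator form an integral domain. So this product is not divisible by $d$, and some $H_j$ is not divisible by $d$.
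\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-small}]
The case $p=31$ was proved in Section~\ref{sec-main}. We realize $E=E_8\oplus E_8$ and $D=\Dp$ in $\R^{16}$ in the standard way, with $E_8=D_8^+$. All lattices below are framed by the roots $e_{2i-1}\pm e_{2i}$, so that $v=(1,0,1,0,\dots)$.

\emph{The primes $3$ and $5$.} Take $X=E$, $Y=D$ and $d=9$ or $5$. The congruence required in Lemma~\ref{lem-criterion} is part of Theorem~\ref{thm-content}. We count the ways of choosing an odd root and an ordered triple of mutually orthogonal even roots having product $-1$ with it. Both lattices have $256$ odd roots.

In each summand $E_8$ the component of $v$ is equivalent to $(2,0,\dots,0)$ under the Weyl group. We may thus assume that the odd roots are the half-integral ones. A triple then corresponds to three disjoint pairs of coordinates, and there are $28\cdot15\cdot6=2520$ of them. In $D$ the even roots having product $-1$ with the odd root $e_1+e_2$ are $-e_1\pm e_k$ with $k\neq1$ odd and $-e_2\pm e_k$ with $k\neq2$ even. They form $6\cdot(2\cdot7\cdot14)=1176$ triples. The difference $256\cdot(2520-1176)=2^{14}\cdot21$ is divisible neither by $9$ nor by $5$.

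\emph{The prime $7$.} The lattice $N=E\cap D$ is generated by $D_8\oplus D_8$ and $(\frac12,\dots,\frac12)$. It has four cosets in its dual, namely $N$, $t_E=E\setminus N$, $t_D=D\setminus N$ and $t_E+t_D$. The minimum of $x\cdot x$ on the last three is $2$, $2$ and $3$. Let $t\mapsto t^*$ interchange $t_E$ and $t_D$ and fix the other two cosets. Then
\[
X=\bigcup_tt\times t,\qquad Y=\bigcup_tt^*\times t
\]
are even unimodular lattices of rank $32$ with root system $D_8^4$.

Let $\mathcal G$ be generated by a $7$-cycle on the coordinates of the first $D_8$ and one on those of the second. It lies in the Weyl group, so it preserves each $t$. By Lemma~\ref{lem-seven} in the Appendix there is an isometry which interchanges the fixed lattices $E^{\mathcal G}$ and $D^{\mathcal G}$, which are distinct. It preserves their intersection $N^{\mathcal G}$, interchanges the nonempty sets $t_E^{\mathcal G}$ and $t_D^{\mathcal G}$, and so preserves their sum $(t_E+t_D)^{\mathcal G}$. Hence $X^{\mathcal G}\cong Y^{\mathcal G}$. By counting orbits (see \eqref{eq-orbit} below), $\theta_X\equiv\theta_Y\bmod7$ in every degree.

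The lattices $X$ and $Y$ are not isometric. In $X$ the sum of any two of the four $D_8$ is an imprimitive sublattice. In $Y$ the sum of the first and the third is primitive, since the vectors of $t_D$ and of $t_E+t_D$ have nonzero components in both copies of $\R^8$.

Now prescribe the Gram matrix and the parities of a basis of $X$. There is no such tuple in $Y$. In $X$ their number is the order of the group of automorphisms which preserve parity. An element of order $7$ in this group would preserve each of the four $D_8$, and also each of the two $D_4$ formed by the even roots of a $D_8$. It would then be trivial, since $D_4$ has $1152$ automorphisms. So the number is prime to $7$, and Lemma~\ref{lem-criterion} applies with $d=7$.
\end{proof}

\section*{Appendix}

We prove Theorem~\ref{thm-content} one prime at a time. All congruences hold in every degree. If a $p$-group $\mathcal G$ acts on a lattice $L$ by isometries, then the orbits in $L^g$ of length prime to $p$ are the fixed points, and so
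\begin{equation}\label{eq-orbit}
\theta_L\equiv\theta_{L^{\mathcal G}}\bmod p
\end{equation}
(cf.~\cite[Theorem~1]{Sk}). If $\mathcal G=\langle\alpha,\beta\rangle\cong(\Z/3\Z)^2$, one has more precisely
\begin{equation}\label{eq-nine}
\theta_L\equiv\theta_{L^\alpha}+\theta_{L^\beta}+\theta_{L^{\alpha\beta}}+\theta_{L^{\alpha^{-1}\beta}}-3\,\theta_{L^{\mathcal G}}\bmod9 ,
\end{equation}
since the right hand side counts every point in an orbit of length $1$ or $3$ exactly once, and counts no other point.

The congruence modulo $7$ follows from \eqref{eq-orbit} and the next lemma.

\begin{Lemma}\label{lem-seven}
Let $\mathcal G$ be generated by a $7$-cycle on the first eight and a $7$-cycle on the last eight coordinates of $\R^{16}$. The fixed lattices of $\mathcal G$ in $E_8\oplus E_8$ and in $\Dp$ are distinct, and they are interchanged by an isometry of the space which they span.
\end{Lemma}

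\begin{proof}
Identify $(x,y,\dots,y)\in\R^8$ with $x+y\sqrt{-7}\in\C$; this preserves lengths. Put $\xi=\frac12(1+\sqrt{-7})$ and $\mathcal O=\Z[\xi]$. The fixed lattice in $E_8\oplus E_8$ becomes $\mathcal O(\xi,0)+\mathcal O(0,\xi)$. The one in $\Dp$ becomes the set of $(z_1,z_2)\in\mathcal O^2$ with $z_1\equiv z_2\bmod2$, that is, $\mathcal O(1,1)+\mathcal O(1,-1)$. Since $\xi\overline\xi=2$, the map
\[
(z_1,z_2)\mapsto\overline\xi^{\,-1}(\overline z_1+\overline z_2,\ \overline z_1-\overline z_2)
\]
is an antilinear isometry. It interchanges $(\xi,0)$ with $(1,1)$, and $(0,\xi)$ with $(1,-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-content}]
Three moduli remain.

\emph{Modulo $5$.} The lattice $E_8$ contains $A_4\oplus A_4$. The product of two Coxeter elements is an automorphism of order $5$ without nonzero fixed vectors, so $\theta_{E_8}\equiv1$. The fixed lattice of three disjoint $5$-cycles in $\Dp$ consists of the $(x,y_1,y_2,y_3)$ in $\Z^4\cup(\Z+\frac12)^4$ with $x+5\sum y_i$ even, with the form $x^2+5\sum y_i^2$. Its determinant is $125$. It contains the five vectors
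\[
(-2,0,0,0),\qquad\tfrac12(1,\varepsilon_1,\varepsilon_2,\varepsilon_3)\quad(\varepsilon_i=\pm1,\ \varepsilon_1\varepsilon_2\varepsilon_3=1).
\]
They have square length $4$, mutual products $-1$ and sum $0$. Any four of them have Gram determinant $125$ and thus form a basis. Permuting the five cyclically defines an automorphism of order $5$ without nonzero fixed vectors. Applying \eqref{eq-orbit} twice gives $\theta_{\Dp}\equiv1$.

\emph{Modulo $9$.} For $0\le b\le5$ let $t_b$ be the theta series of the fixed lattice of $b$ disjoint $3$-cycles in $\Dp$. For $b\le3$, formula \eqref{eq-nine} applied to two further $3$-cycles gives $t_b\equiv2t_{b+1}-t_{b+2}$. Hence
\[
\theta_{\Dp}=t_0\equiv5t_4-4t_5 .
\]
Let $\mathcal H$ be the ring of Hurwitz quaternions and $\omega=\frac12(-1+i+j+k)$. The lattice $D_4=(1+i)\mathcal H$ is a two-sided ideal with quotient $\F_4$. For $r=1,3$ let
\[
N_r=\{(x,y)\in\mathcal H^2:\ x\equiv y\bmod D_4\},\quad\text{with the form }x\overline x+r\,y\overline y .
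\]
It has the commuting automorphisms
\[
\alpha(x,y)=(\omega x\omega^{-1},y),\quad\alpha'(x,y)=(x,\omega y\omega^{-1}),\quad\beta(x,y)=(\omega x,\omega y)
\]
of order $3$. One has $N_1=E_8$ and $\theta_{N_3}=t_4$. Since $\alpha$ permutes $i,j,k$ cyclically, $\theta_{N_3^\alpha}=t_5$.

Let $u_r$ be the theta series of $\sqrt r\,A_2$. By \eqref{eq-orbit}, $u_r\equiv1\bmod3$. The maps $\beta$, $\alpha^{-1}\beta$ and $\alpha'^{-1}\beta$ fix only $0$. The map $\alpha\beta$ fixes the $(x,0)$ with $x\in D_4$ orthogonal to $1$ and $\omega$, which form a lattice $A_2$. Likewise $\alpha'\beta$ fixes a lattice $\sqrt r\,A_2$, which is contained in $N_r^\alpha$. Let $K_r$ be the fixed lattice of $\langle\alpha,\alpha'\rangle$. Applying \eqref{eq-nine} to $\langle\alpha,\beta\rangle$ on $N_r$ and to $\langle\alpha',\beta\rangle$ on $N_r^\alpha$ we find
\[
\theta_{N_r}\equiv\theta_{N_r^\alpha}+u_1-1,\qquad\theta_{N_r^\alpha}\equiv\theta_{K_r}+u_r-1 .
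\]
The lattice $K_r$ consists of the pairs $(a+b,a-b)$ with $a,b\in\Z[\omega]$. For $r=1$ its form is $2a\overline a+2b\overline b$, so $\theta_{K_1}=u_1^2\equiv2u_1-1$. For $r=3$ it is $2a\overline a+2b\overline b+2(a-b)\overline{(a-b)}$, so $K_3$ is the lattice of triples of vectors of $A_2$ with sum zero. Formula \eqref{eq-nine}, applied to the cyclic shift and to multiplication by $\omega$, gives $\theta_{K_3}\equiv2u_3-1$. In both cases it follows that $\theta_{N_r^\alpha}\equiv3u_r-2\equiv1$ and $\theta_{N_r}\equiv u_1$. Therefore
\[
\theta_{\Dp}\equiv5u_1-4\equiv2u_1-1\equiv u_1^2\equiv\theta_{E_8}^2 .
\]

\emph{Modulo $2^{14}$.} By \eqref{eq-code} both series are polynomials in the $X_c=\theta[c,0](2\tau)$, $c\in\F_2^g$, namely the weight enumerators of genus $g$ of the codes $e_8\oplus e_8$ and $d_{16}^+$. For $c\ne0$ the series $X_c$ is divisible by $2$. By the rank of a monomial $\prod X_{c_k}$ we mean the dimension of the span of the $c_k$. The two codes have the same weight enumerator in genus $2$ (see \cite{Ru}), so the monomials of rank at most $2$ cancel in $F_g$. We consider those of rank at least $3$. Call a monomial \emph{special} if it equals $X_0^8\prod_{c\in W}X_c^2$ for an affine plane $W$ not containing $0$.

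A $g$-tuple of words of $e_8$ is an affine map $\F_2^3\to\F_2^g$. Hence $\theta_{E_8}=\sum_WM_W$, where $W$ runs through the affine subspaces of $\F_2^g$ of dimension $k\le3$,
\[
M_W=\nu_k\prod_{c\in W}X_c^{2^{3-k}},\qquad(\nu_0,\nu_1,\nu_2,\nu_3)=(1,14,168,1344).
\]
If $0\in W$, then $M_W$ has rank $k$ and is divisible by $1,2^5,2^9,2^{13}$ for $k=0,1,2,3$. If $0\notin W$, it has rank $k+1$ and is divisible by $2^8,2^9,2^{11},2^{14}$. A product $M_WM_{W'}$ of rank at least $3$ with $W,W'\ne\{0\}$ has a factor of rank at least $2$, and so it is divisible by $2^9\cdot2^5$. The terms $2M_{\{0\}}M_W$ of rank at least $3$ are divisible by $2^{14}$, except for $336$ times each special monomial.

A $g$-tuple of words of $d_{16}^+$ has the columns $c_i,c_i+b$ ($1\le i\le8$), where $b,c_i\in\F_2^g$ and $\sum c_i=0$. If $b\ne0$, the monomial is divisible by $2^8$. It is unchanged when $b$ is added to an even number of the $c_i$, so these tuples contribute multiples of $2^{15}$. Let $b=0$, and let $z$ of the $c_i$ be zero. For rank at least $3$ we have $z\le4$. The monomial is divisible by $2^{16-2z}$, and it occurs $\binom8z\nu$ times, where $\nu$ is the number of arrangements of the nonzero $c_i$. For $z\le2$ this gives a multiple of $2^{14}$. The same holds for $z=3$, where $\nu$ is one of $20,30,60,120$. For $z=4$ we obtain each special monomial $8!/4!=1680$ times.

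Thus $F_g$ is congruent modulo $2^{14}$ to $336-1680=-2^6\cdot21$ times the sum of the special monomials. Each of them is divisible by $2^8$, which completes the proof.
\end{proof}

\end{document}
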